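\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\nr}{\mathrm{n}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\Ngklt}{\operatorname{Ngklt}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Base point free theorem with arbitrary singularities]{Base point free theorem for generalized pairs with arbitrary singularities}
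\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace log canonicity and log bigness in the base point free theorem for generalized pairs by conditions that are necessary and sufficient. The main tool is a semi-ampleness criterion for line bundles on arbitrary complex projective schemes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\Cc$.

Let $(X,\Delta,\Mm)/U$ be a generalized pair (g-pair) with rational coefficients, and let $L$ be a nef $\Qq$-divisor such that $A=L-(K_X+\Delta+\Mm_X)$ is nef. Xie \cite[Theorems 1.1 and 1.4]{Xie22} proved that $L$ is semi-ample if the g-pair is generalized log canonical (glc) and $A$ is log big. He also raised the problem of finding exactly where semi-ampleness fails for g-pairs.

Several related results are known. For ample $A$, the NQC condition was removed in \cite{CHLX23}. For gklt g-pairs there is a version with abundance in place of bigness \cite{Cha21}, and a K\"ahler version \cite{HX26}. For ordinary pairs, Ambro and Fujino allow non-lc singularities, provided that $A$ is log big and the multiples of $L$ are already generated on the non-lc subscheme \cite{Amb03,Fuj16}. Recently OpenAI proved log abundance (see \cite{HJL26}), and showed that a nef divisor $K_X+B+M$ is numerically semi-ample if $(X,B)$ is klt, $K_X+B$ is pseudo-effective and $M$ is nef \cite{OAI26}. On the other hand, even a nef and log abundant glc g-pair need not be semi-ample \cite[Section 2]{LX22}.

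We give an exact criterion, with no assumption on the singularities and no bigness. It uses the following notion.

\begin{defn}
Let $X\to U$ be a projective morphism of schemes of finite type and $L$ a nef$/U$ line bundle. A \emph{null curve} is a one-dimensional closed subscheme of $X$, supported in finitely many closed fibres, such that $L$ has degree zero on each of its components. It may be reducible and non-reduced. We call $L$ \emph{curve-trivial} if it is nef$/U$ and its restriction to every null curve is trivial.
\end{defn}

We write $V^\nr$ for the normalization of $V$, and $\Nlc(X,\Delta,\Mm)$ for the closed set where the g-pair is not glc.

\begin{thm}\label{main}
Let $(X,\Delta,\Mm)/U$ be a $\Qq$-g-pair with arbitrary singularities. Let $L$ be a nef$/U$ Cartier divisor such that $A:=aL-(K_X+\Delta+\Mm_X)$ is nef$/U$ for some $a>0$. Then $\Oo_X(mL)$ is globally generated over $U$ for all $m\gg0$ if and only if
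\begin{enumerate}
\item[(a)] $L$ is curve-trivial, and
\item[(b)] $\kappa(V^\nr,L)\ge0$ for every subvariety $V\subset\Nlc(X,\Delta,\Mm)$ lying in a closed fibre.
\end{enumerate}
If the g-pair is glc, then {\rm(b)} is empty and {\rm(a)} need only be tested on the null curves of $\Sigma$. Here $\Sigma$ is the reduced union of those glc centers, $X$ included, on which $A$ is not big$/U$.
\end{thm}

So $L$ is semi-ample exactly when some positive multiple satisfies (a) and (b). Xie's two theorems are the case where $\Nlc(X,\Delta,\Mm)$ and $\Sigma$ are both empty. The reduction to $\Sigma$ is proved here only for glc g-pairs.

The non-glc locus carries no useful adjoint structure. We therefore need a criterion for all line bundles on all projective schemes. It is an analogue, for semi-ampleness, of the Nakai--Moishezon criterion.

\begin{thm}\label{criterion}
Let $X\to U$ be a projective morphism of schemes of finite type and $L$ a line bundle on $X$. Then $L$ is semi-ample over $U$ if and only if some positive power of $L$ is curve-trivial and $\kappa(V^\nr,L)\geq0$ for every subvariety $V$ of a closed fibre.
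\end{thm}

Its core is a gluing theorem that needs no stratification.

\begin{thm}\label{descent}
Let $f:Y\to X$ be a surjective morphism of schemes projective over $U$, and let $L$ be a curve-trivial line bundle on $X$. If $f^*L$ is semi-ample over $U$, then so is $L$.
\end{thm}

\begin{cor}\label{cor}
Let $L$ be a curve-trivial line bundle on a projective scheme $X$.
\begin{enumerate}
\item $L$ is semi-ample if it is so on the reduced exceptional locus $\mathbb E(L)$.
\item $L$ is semi-ample if each component of $X_{\rm red}^\nr$ carries a glc $\Qq$-g-pair with $L-(K+\Delta+\Mm)$ nef. This covers semi-log canonical g-pairs.
\item In the setting of Theorem \ref{main}, if $L$ has no null curve and is ample on $\Nlc(X,\Delta,\Mm)$, then $L$ is ample.
\end{enumerate}
\end{cor}

Part (1) is a characteristic zero form of Keel's theorem \cite{Kee99}; compare \cite{Bir17}, where $\mathbb E(L)$ has to be thickened. For smooth $X$ and $\Delta=\Mm=0$, part (3) contains the statement conjectured by Serrano \cite{Ser95}.

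\medskip
\noindent\textit{Sketch of the proofs.} Two things obstruct the descent of semi-ampleness in characteristic zero (cf. \cite{Kol12}, and the hypotheses on Hodge bundles in \cite{BFMT25}). The first is infinitesimal. Curve-triviality turns it into a partial connection on an ample line bundle, and Bott's vanishing argument \cite{Bot70} removes it. The second is that a gluing relation may be infinite. We let the components of the relation act on the spaces $H^0(K_Z+mH)$. A Lefschetz formula shows that their traces are polynomials in $m$, whose leading coefficients detect the diagonal. As in Burnside's argument for linear groups of finite exponent, finiteness follows. This proves Theorem \ref{descent}. We deduce Theorem \ref{criterion} by Keel's induction, after moving fibres out of a divisor in the manner of Miyaoka and Kawamata.

For Theorem \ref{main} we must also produce sections on glc centers. Here we use the $\Pp^1$-bundle over $X\times X$ introduced by OpenAI. The division of its special subvarieties into multisections and correspondences between finite covers is also theirs \cite{OAI26}. The jet estimate is quoted from Hu, Ji and Liu \cite{HJL26} as Theorem \ref{HJL}. It is the only result from 2026 on which our proofs depend, and Theorems \ref{criterion} and \ref{descent} do not use it. Since $K_X$ need not be pseudo-effective for us, we control moving subvarieties $V$ by the ratio $\nu(L|_V)/\dim V$.

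\medskip
The next example shows why the conditions take the form they do.

\begin{ex}
(1) \emph{Reduced curves do not suffice.} Let $X$ be the ruled surface given by the non-split extension of $\Oo$ by $\Oo$ on an elliptic curve, and let $L$ be its distinguished section. Then $L-K_X\sim3L$ is nef. The only reduced null curve is the section, and $L$ is trivial on it. But $\kappa(L)=0$ and $L\not\equiv0$.

(2) \emph{Condition} (b) \emph{is needed.} Let $L_S$ be Mumford's strictly nef divisor with $L_S^2=0$ on a surface $S$. Let $p:X=\Pp(\Oo\oplus\Oo(H))\to S$ with $H$ sufficiently ample, and let $S_0$ be the negative section. Then $-(K_X+2S_0)\sim p^*(H-K_S)$ is nef, and $p^*L_S$ is curve-trivial but not semi-ample.

(3) \emph{In Theorems \ref{criterion} and \ref{descent} one power must work for all null curves.} Let $E=\Cc/\Zz[i]$ and let $H$ be the ample line bundle obtained as the quotient of $\Cc\times\Cc$ by the maps
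$$T_\lambda(z,w)=\bigl(z+\lambda,\ w\exp(2\pi z\bar\lambda+\pi|\lambda|^2)\bigr),\qquad\lambda\in\Zz[i].$$
The identity of $\Cc\times\Cc$ induces $(2+i)^*H\simeq(2-i)^*H$. Take disjoint, projectively equivalent embeddings $\iota_\pm:E\to\Pp^3$. Glue $E\times\Pp^3$ to itself along the two curves $z\mapsto((2\pm i)z,\iota_\pm(z))$. The result $X$ is projective, and $H$ descends to a line bundle $L$ which is semi-ample on $X^\nr$.

Put $u=(2+i)/(2-i)$, which is not a root of unity. The fibres over the points $u^kz$ are joined by chains of null curves, so $L$ is not semi-ample.

The monodromy of $L$ along a connected finite union of fibres is a finitely generated subgroup of the stabilizer of a point $z$ in the group generated by $\rho(z,w)=(uz,w)$ and the $T_\lambda$ with $\lambda\in\Qq(i)$. If $z\notin\Qq(i)$, this stabilizer consists of roots of unity acting on $w$. If $z\in\Qq(i)$, it is conjugate to the stabilizer of $0$, which is generated by $\rho$ and roots of unity. In both cases a local generator of $H$ is preserved up to roots of unity. Hence $L$ is torsion on every null curve.
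\end{ex}

\section{Preliminaries}

\subsection{Notation}
Our theorems are local on $U$, so from now on $U$ is affine. Schemes are projective over $U$, positivity is relative to $U$, and ``projective'' alone means projective over $\Cc$. A \emph{contraction} is a projective morphism $f$ with $f_*\Oo=\Oo$. We often omit pullbacks.

For g-pairs we follow \cite{Xie22}. In a $\Qq$-g-pair, $X$ is normal, $\Delta\geq0$, $\Mm$ is a nef $\Qq$-Cartier b-divisor, and $K_X+\Delta+\Mm_X$ is $\Qq$-Cartier. Write its pullback to a log resolution carrying $\Mm$ as $K_Y+\Delta_Y+\Mm_Y$. Then $\Nlc$ and $\Ngklt$ are the images of $\Delta_Y^{>1}$ and $\Delta_Y^{\geq1}$.

Let $L$ be nef. A \emph{null set} is a projective closed subset on which $L$ is numerically trivial; finite sets are allowed. For a projective closed subset $V$, let $\nu(V)$ be the largest numerical dimension of $L$ on a component of $V$, with $\nu(\emptyset)=-\infty$. On a projective variety, $L$ has \emph{maximal nef dimension} if no null curve passes through a very general point. It is \emph{abundant} if $\kappa=\nu$ on the normalization. We write $D\preceq D'$ if $D'-D$ is pseudo-effective.

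\subsection{Curve-trivial line bundles}

\begin{lem}\label{formal}
If $L$ is curve-trivial on $X$ and $F$ is a null set, then $L$ has a generator on the formal completion $\hat X_F$.
\end{lem}

\begin{proof}
We may assume that $F$ is connected of positive dimension. Let $G\subset X$ be a closed subscheme with support $F$, and embed $G$ in $\Pp^N$. By Serre duality, a linear form on $H^1(\Oo_G)$ is an element of $\Ext^{N-1}(\Oo_G,\omega_{\Pp^N})$. The term of degree $N-1$ in the minimal injective resolution of $\omega_{\Pp^N}$ is a sum of sheaves supported on curves. So the element is represented by a map with image $\Oo_C$, where $\dim C\le1$, and the form factors through $H^1(\Oo_C)$.

Taking a union, we get a null curve $C\subset G$ such that $H^1(\Oo_G)\to H^1(\Oo_C)$ is injective. Thus $\Pic^0G\to\Pic^0C$ has finite kernel. A power of the numerically trivial bundle $L|_G$ lies in $\Pic^0G$, so $L|_G$ has finite order $r$.

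It defines a connected \'etale $\mu_r$-cover of $G$. Choose a connected reduced curve in this cover containing a whole fibre, and let $C'$ be its image. The cover is connected over $C'$. It is also trivial over $C'$, because $L|_{C'}$ is. Hence $r=1$.

Finally, fix a generator on $F_{\rm red}$. Its lifts to the infinitesimal neighbourhoods form an inverse system of non-empty finite-dimensional affine spaces. Such a system has a non-empty limit.
\end{proof}

\begin{lem}\label{basic}
Let $L$ be curve-trivial on $X$.
\begin{enumerate}
\item The pullback of $L$ by any morphism over $U$ is curve-trivial.
\item If $f:X\to Z$ is a contraction whose fibres are null sets, then $L=f^*H$ with $H$ curve-trivial. In particular, if $L$ is semi-ample, then $L^m$ is generated for all $m\gg0$.
\item If $X$ is a projective variety, there are a resolution $Y\to X$ and a contraction $h:Y\to T$, with $T$ smooth, such that $L=h^*H$ with $H$ curve-trivial of maximal nef dimension. Moreover $L$ is abundant if and only if $H$ is big.
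\end{enumerate}
\end{lem}

\begin{proof}
For (1), the scheme-theoretic image of a null curve is a null curve or is finite.

For (2), apply Lemma \ref{formal} and the theorem on formal functions, first to the fibres of $f$ and then to preimages of null curves.

For (3), take the nef reduction of $X^\nr$ \cite{BCE02} and flatten its graph over a smooth $T$. Since $L$ is nef and numerically trivial on the general fibre, it is numerically trivial on every fibre of the flat family. Resolve and apply (2). The last assertion holds because an abundant nef divisor has nef dimension $\nu(L)$.
\end{proof}

\subsection{Partial connections}
Let $\delta:\Oo_Z\to\cQ$ be an $\Oo_U$-linear derivation into a coherent sheaf. A \emph{connection} on a line bundle $H$ is a map $\nabla:H\to H\otimes\cQ$ satisfying the Leibniz rule for $\delta$. It induces connections on all powers of $H$, and sections killed by them are called \emph{flat}. We say that $\nabla$ is \emph{formally trivial} at a closed point $z$ if $\hat H_z$ has a flat generator.

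Let $\cQ_\delta$ be the submodule generated by $\delta(\Oo_Z)$. The classes of $\nabla e/e$, for local generators $e$, glue to a section $\theta$ of $\cQ/\cQ_\delta$.

\begin{lem}\label{bott}
\begin{enumerate}
\item If $\nabla$ is formally trivial at $z$, then $\theta$ vanishes near $z$.
\item Suppose $\theta=0$. Let $V\subset Z$ be a subvariety with generic point $\eta$, such that $H|_V$ is nef and big and $I_V\cQ_\eta=0$. Then $(\cQ_\delta)_\eta=\delta(I_{V,\eta})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The section $\theta$ vanishes after completion at $z$.

(2) The sheaf $\bar\cQ=\cQ_\delta/(I_V\cQ_\delta+\Oo_Z\delta(I_V))$ is a quotient of $\Omega_{V/U}$. Since $\delta$ is linear on $I_{V,\eta}$, it suffices to show that $\bar\cQ_\eta=0$. As $\theta=0$, the Atiyah class of $H|_V$ maps to zero in $H^1(\bar\cQ)$.

Let $V'$ be a resolution of a component of a general fibre of $V$ over its image in $U$, and put $d=\dim V'$. Then $c_1(H)\in H^1(\Omega_{V'})$ comes from $H^1(\mathcal N)$, where $\mathcal N\subset\Omega_{V'}$ is generated by the kernel of $\Omega_{V/U}\to\bar\cQ$. If $\bar\cQ_\eta\ne0$, then $\mathcal N$ has rank less than $d$. In that case $\mathcal N^{\otimes d}\to\Omega^d_{V'}$ is zero, so $H^d\cdot V'=0$. This contradicts bigness.
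\end{proof}

\begin{lem}\label{obstruction}
Let $L$ be curve-trivial on $Y$, and let $Y_0\subset Y$ be defined by an ideal $I$ with $I^2=0$. Let $g:Y_0\to Z$ be a contraction with $L|_{Y_0}=g^*H$. The boundary maps $H^m\to H^m\otimes R^1g_*I$ come from a connection on $H$ which is formally trivial everywhere. A section of $H^m$ lifts to $Y$, locally on $Z$, if and only if it is flat.
\end{lem}

\begin{proof}
The Leibniz rule is immediate on \v Cech cocycles, and the last assertion is the long exact sequence.

Fix $z\in Z$, and let $J\subset\Oo_Y$ be the preimage of $\mathfrak m_z\Oo_{Y_0}$. Lemma \ref{formal} gives a generator of $L$ on the $J$-adic completion. It induces a generator $e$ of $\hat H_z$. Choose $e_k\in H_z$ congruent to $e$ modulo $\mathfrak m_z^k$. Then $e_k$ lifts to $L/J^kL$, so $\nabla e_k$ maps to zero in $H^1(L\otimes I/(I\cap J^k))$. By Artin--Rees, $I\cap J^k\subset\mathfrak m_z^{k-c}I$ for a fixed $c$. The theorem on formal functions now gives $\nabla e=0$.
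\end{proof}

\section{Gluing relations without a stratification}

\begin{defn}
A \emph{gluing datum} for a nef line bundle $H$ on $Z$ consists of morphisms $\alpha,\beta:W\to Z$ over $U$ and an isomorphism $\phi:\beta^*H\to\alpha^*H$. A section $s$ of $H^m$ is \emph{invariant} if $\alpha^*s=\phi^m(\beta^*s)$.

The datum is \emph{formally trivial} if, for every null set $F\subset Z$, there is a generator $e$ of $H$ on $\hat Z_F$ such that $\alpha^*e=\phi(\beta^*e)$ on the completion of $W$ along $\alpha^{-1}F\cap\beta^{-1}F$.
\end{defn}

We will repeatedly \emph{pass to the quotient}, in the following sense. Let $H$ be ample, with a formally trivial connection or gluing datum. Suppose that the flat (resp. invariant) sections of the positive powers of $H$ have no common zero. The section ring of $H$ is then finite over the subalgebra $B$ of such sections, and we get a finite morphism $\pi:Z\to Z_1=\operatorname{Proj}B$.

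The sheaf $\Oo_{Z_1}$ consists of the flat (resp. invariant) elements of $\pi_*\Oo_Z$. The corresponding subsheaf $H_1\subset\pi_*H$ is the kernel of a linear map of coherent sheaves on $Z_1$. Completion is exact, so every flat (resp. invariant) formal generator along a fibre of $\pi$ lies in $\hat H_1$. Hence $H_1$ is an ample line bundle with $\pi^*H_1=H$, and all these formal generators descend to $Z_1$.

\begin{prop}\label{flat}
Let $H$ be ample on $Z$, with a connection that is formally trivial at every closed point. Then the flat sections of the positive powers of $H$ have no common zero.
\end{prop}

\begin{proof}
We use induction on $\dim\Supp\cQ$, the case $\cQ=0$ being clear.

Suppose first that $I_V\cQ=0$ for a subvariety $V$ with $V=\Supp\cQ$. By Lemma \ref{bott}(1) we may replace $\cQ$ by $\cQ_\delta$. The map $\delta:I_V\to\cQ$ is linear; let $\cQ'$ be its image. By Lemma \ref{bott}(2), the support of $\cQ/\cQ'$ has dimension less than $\dim V$. By induction there are sections $s_i$ of some $H^m$, without common zero, such that $\nabla s_i\in H^0(H^m\otimes\cQ')$.

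Replace the $s_i$ by high powers. Serre vanishing gives $t_i\in H^0(H^m\otimes I_V)$ with $\nabla t_i=\nabla s_i$. The flat sections $s_i-t_i$ have no common zero on $V$. The sections of $H^m\otimes I_V^2$ are also flat, and for large $m$ they have no common zero outside $V$.

A general $\cQ$ has a finite filtration whose quotients are of the kind just treated. Apply the above to the top quotient $\cQ/\cQ''$ and pass to the quotient $Z_1$. On $Z_1$ we obtain a formally trivial connection with values in $\pi_*\cQ''$. This sheaf has a shorter filtration of the same kind, so we conclude by repeating the step.
\end{proof}

Next we prove finiteness of the relation. Consider a gluing datum in which $Z$ is normal and $H$ is nef and big on each component. Assume that $W$ is a disjoint union of varieties, each mapped onto a component of $Z$ by $\alpha$ and by $\beta$.

A \emph{chain} of length $r\ge0$ is a subvariety $P$ of a fibre product over $Z$ of $r$ copies of $W$ or its transpose, such that the projections $q_0,\dots,q_r:P\to Z$ are all onto components. Let $\mathcal R$ be the set of images $\Gamma=(q_0,q_r)(P)\subset Z\times_UZ$ of chains. Put $N=p_1^*H\otimes p_2^*H^{-1}$. Composing copies of $\phi^{\pm1}$ gives a generator $\phi_P$ of $N$ on $P$.

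A fibre of one projection of $\Gamma$ is a null set in the other factor. Since $H$ is big, both projections of $\Gamma$ are therefore generically finite.

\begin{prop}\label{finite}
Suppose that this datum is formally trivial. Then $\phi_P$ descends to a generator $\phi_\Gamma$ of $N|_\Gamma$ that does not depend on $P$, and the set $\mathcal R$ is finite.
\end{prop}

\begin{proof}
\emph{Step 1: the generators.} Let $(z,z')\in\Gamma$ be a closed point. The images of the fibre $P_{(z,z')}$ under all the $q_j$ form a null set $F$. Take $e$ for $F$ as in the definition. Along this fibre we have formally
$$\phi_P=p_1^*e/p_2^*e.$$
So the class of $\phi_P$ in $((q_0,q_r)_*\Oo_P/\Oo_\Gamma)\otimes N$ vanishes after completion at every closed point. Thus $\phi_P$ descends to $\Gamma$. Using one null set for two chains shows independence of $P$. Taking $z=z'$ shows that
\begin{equation}\label{one}
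\phi_\Gamma=1\ \text{ on the scheme-theoretic intersection of $\Gamma$ with the diagonal.}
\end{equation}

\emph{Step 2: the operators.} We may assume that all components of $Z$ are linked by chains. The set $\mathcal R$ is countable, so its finiteness can be checked on the fibre over a very general point of the image of $Z$ in $U$. Formal triviality is preserved by restriction to this fibre and by pullback to a resolution. So let $Z$ be smooth and projective of pure dimension $d$. We may assume $d>0$.

For $m\geq1$ put $V_m=H^0(\omega_Z\otimes H^m)$. The higher cohomology vanishes by Kawamata--Viehweg. Each $\Gamma\in\mathcal R$ acts on $V_m$ by pullback and trace of canonical forms:
$$T_\Gamma s=\operatorname{Tr}_{p_1}(\phi_\Gamma^m\,p_2^*s).$$
Evaluating at general points and using Step 1, we find
$$T_\Gamma T_{\Gamma'}=\sum n_{\Gamma''}T_{\Gamma''},$$
where $\sum n_{\Gamma''}\Gamma''$ is the composite of the two correspondences over the generic points. It is an effective sum of members of $\mathcal R$, independent of $m$.

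If $\Gamma$ is the diagonal of a component $Z'$, then $\operatorname{tr}(T_\Gamma|V_m)=\chi(Z',\omega\otimes H^m)$. This is a polynomial of degree $d$ with positive leading coefficient.

\emph{Step 3: for every other $\Gamma$, the trace is a polynomial in $m\geq1$ of degree less than $d$.} Integration over $\Gamma$ is a linear form on $H^d(\Oo_\Gamma\otimes p_2^*\omega_Z)$. By Serre duality on $Z\times Z$ it is a morphism $c:\Oo_\Gamma\to p_1^*\omega_Z[d]$. The composite
$$\Oo_{Z\times Z}\to\Oo_\Gamma\xrightarrow{\phi_\Gamma^m}\Oo_\Gamma\otimes N^m\xrightarrow{c}p_1^*\omega_Z\otimes N^m[d]$$
is an element of $H^d(p_1^*\omega_Z\otimes N^m)=V_m\otimes V_m^\vee$. Up to a fixed sign it is $T_\Gamma$, and its trace is its restriction to the diagonal $\iota:Z\to Z\times Z$, integrated over $Z$.

Put $\mathcal K=\mathbf L\iota^*\Oo_\Gamma$. As $\iota^*N=\Oo_Z$, multiplication by $\phi_\Gamma$ induces an endomorphism $\psi$ of $\mathcal K$. Up to the same sign, the trace is the integral of
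$$\Oo_Z\to\mathcal K\xrightarrow{\psi^m}\mathcal K\to\omega_Z[d],$$
where the outer maps do not depend on $m$. So it suffices to prove $(\psi-1)^d=0$.

Let $O\subset Z$ be an affine open set. By \eqref{one}, some section of $N$ on $O\times O$ restricts to $\phi_\Gamma$ on $\Gamma$ and to $1$ on the diagonal. Hence $\psi-1$ vanishes on $O$.

If endomorphisms $u,u'$ of $\mathcal K$ vanish on open sets $O,O'$ respectively, then $u'u$ vanishes on $O\cup O'$. Indeed, there $u$ factors through the local cohomology complex of $\mathcal K$ along the complement of $O$, and this complex is supported in $O'$. The support of $\mathcal K$ has dimension less than $d$, so it is covered by $d$ affine open subsets of $Z$. This gives $(\psi-1)^d=0$.

\emph{Step 4: finiteness.} Suppose that a finite sum $\sum a_\Gamma T_\Gamma$ is zero on $V_1\oplus\dots\oplus V_{d+1}$. Multiply by the operator of the transpose $\Gamma_0^t$ of some $\Gamma_0\in\mathcal R$. The trace of the product is a polynomial of degree at most $d$ with $d+1$ zeros, so it is zero.

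The composite of $\Gamma$ and $\Gamma_0^t$ contains a diagonal component exactly when $\Gamma=\Gamma_0$. So the coefficient of $m^d$ is a positive multiple of $a_{\Gamma_0}$, and $a_{\Gamma_0}=0$. The $T_\Gamma$ are thus linearly independent operators on a finite-dimensional space.
\end{proof}

In particular, on general points of $Z$ the datum generates an equivalence relation with finite classes.

\begin{prop}\label{glue}
Let $H$ be ample on $Z$, with a formally trivial gluing datum in which $\alpha$ and $\beta$ are finite. Then the invariant sections of the positive powers of $H$ have no common zero.
\end{prop}

\begin{proof}
We use induction on $d=\dim W$, the case $W=\emptyset$ being clear.

Suppose the result holds for a subscheme $W_0\subset W$ whose ideal $J$ has square zero. After passing to the quotient by $W_0$, we have $\alpha=\beta$ and $\phi=1$ on $W_0$. Then $s\mapsto\alpha^*s-\phi(\beta^*s)$ is a formally trivial connection with values in $\alpha_*J$, and Proposition \ref{flat} applies. So we may assume that $W$ is reduced.

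By Serre vanishing we may replace $Z$ by the reduced union of $\alpha(W)$ and $\beta(W)$, since sections vanishing on this union are invariant. Now $\dim Z=d$.

Let $W_1$ be the normalization of the union of the $d$-dimensional components of $W$, and $W_2$ the union of the others. The datum on $W_1$ lifts to $Z^\nr$, and Proposition \ref{finite} applies to it. Every $\Gamma\in\mathcal R$ is finite over $Z^\nr$. For a section $s$ of $H^m$ on $Z^\nr$, form on each component the product
$$\prod_\Gamma\operatorname{Norm}_{p_1}(\phi_\Gamma^m\,p_2^*s)$$
over those $\Gamma$ that $p_1$ maps onto this component. At a general point this is the product of the values of $s$ over the equivalence class, so it is $W_1$-invariant. It is nonzero at a given point if $s$ is nonzero on a certain finite set. After taking powers to make the degrees equal, we get $W_1$-invariant sections without common zero. Pass to the quotient $Z^\nr\to Z_1$.

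Let $C\subset Z$ and $D\subset Z^\nr$ be the conductor subschemes. Consider the gluing datum
$$D\sqcup(Z^\nr\times_ZW_2\times_ZZ^\nr)\rightrightarrows Z_1\sqcup C,$$
where $D$ maps to $Z_1$ and to $C$, and the second piece maps to $Z_1$ by its two projections. It is formally trivial, because invariant formal generators on $Z$ induce such generators on $Z_1$ and $C$. Its source has dimension less than $d$, so its invariant sections have no common zero.

By the conductor square, these sections are sections on $Z$. They are $W$-invariant because $W$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
We use induction on $\dim X$. By Stein factorization and norms, semi-ampleness descends along projective surjections onto normal varieties. So $L$ is semi-ample on $X_{\rm red}^\nr$.

Suppose that $X$ is reduced, with conductor subschemes $C\subset X$ and $D\subset X^\nr$. By induction $L|_C$ is semi-ample. Let $X^\nr\sqcup C\to Z$ and $D\to W$ be the contractions defined by $L$. By Lemma \ref{basic}, $L$ descends to ample line bundles on $Z$ and $W$. We obtain a gluing datum $W\rightrightarrows Z$ with finite maps, whose invariant sections are the sections on $X$. It is formally trivial by Lemma \ref{formal} and the theorem on formal functions. By Proposition \ref{glue}, $L$ is semi-ample.

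It remains to pass from a subscheme $X_0$ to $X$ when its ideal $I$ has square zero. Let $g:X_0\to Z$ be the contraction defined by $L$, and write $L|_{X_0}=g^*H$. By Lemma \ref{obstruction} and Proposition \ref{flat}, there are sections of some $H^m$ without common zero that lift to $X$ locally on $Z$. After taking powers we have $H^1(Z,H^m\otimes g_*I)=0$, and then they lift globally.
\end{proof}

\section{The criterion on projective schemes}

\begin{prop}\label{move}
Let $X$ be a normal Cohen--Macaulay projective variety of dimension $n$, and let $L$ be curve-trivial with $0<\nu:=\nu(L)<n$. Let $D\sim_\Qq L$ be a $\Qq$-divisor, not necessarily effective. Let $E\neq\emptyset$ be a seminormal union of components of $D$ with positive coefficients. Assume that
\begin{enumerate}
\item on each component of $E$, the bundle $L$ is abundant of numerical dimension $d:=\nu-1$;
\item $\nu(E\cap D')<d$ for every other component $D'$ of $D$.
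\end{enumerate}
Then $L$ is abundant.
\end{prop}

\begin{proof}
\emph{Step 1: a fibration on an open subset of $E$.} Apply Lemma \ref{basic}(3) to each component of $E$. We get a surjection $Y\to E$ and a contraction $h:Y\to Z$, where $Z$ is smooth of pure dimension $d$ and $L=h^*H$ with $H$ nef and big.

A component of $Y\times_EY$ on which $L$ has numerical dimension $d$ dominates a component of $Z$ under both projections. The other components do so under neither. Those of the first kind form a gluing datum, which is formally trivial by Lemma \ref{formal}. By Proposition \ref{finite} its general equivalence classes are finite.

Taking symmetric functions over these classes, we find invariant rational functions $x_1,\dots,x_d$ on $Z$ that are algebraically independent on each component. Choose dense open sets $T^0\subset\mathbb A^d$ and $Z^0\subset Z$ such that $x:Z^0\to T^0$ is finite. Shrinking them, we arrange that $Z^0$ misses the images of the components of the second kind and, by (2), of the preimages of the sets $E\cap D'$.

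On a component of the first kind, the two preimages of $Z^0$ coincide, because both are dense and proper over $T^0$ by the same rational map. So $h^{-1}(Z^0)$ is the preimage of an open set $E^0\subset E$. By seminormality the $x_i$ descend to a proper morphism $g:E^0\to T^0$. Its fibres are null sets and meet no other component of $D$.

\emph{Step 2: after shrinking $T^0$, the map $g$ extends to the $k$-th infinitesimal neighbourhood.} Let $E_k$ be defined by $I_E^k$, and let $E_k^0$ be its open subscheme supported on $E^0$. Suppose that $g$ extends to $E^0_k$.

By flattening, choose a projective birational model $T$ of $T^0$ such that $L$ is numerically trivial on all fibres of the closure of the graph of $g$ over $T$. Shrink so that $T^0\subset T$. Blow up $E_{k+1}$ outside $E^0$, to get a projective scheme $Y'$ with two properties: $E^0_{k+1}$ is schematically dense in $Y'$, and the closure $Y'_0$ of $E_k^0$ maps to $T$.

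Let $Y_0'\to Z'\to T$ be the Stein factorization. Then $L$ descends to $Z'$ and is nef and big on each component. The ideal of $Y'_0$ in $Y'$ is killed by the nilradical. Apply Lemma \ref{obstruction}, and then Lemma \ref{bott} to the components of $Z'_{\rm red}$. At the generic points of $Z'$, each $x_i$ becomes flat after adding a nilpotent function. So it lifts to $E_{k+1}$ over a smaller $T^0$.

\emph{Step 3: the fibres move.} Let $F$ be a very general fibre of $g$. It has pure dimension $n-\nu$, and we may assume that it lies over the origin. By Step 2 the $x_i$ lift to every infinitesimal neighbourhood of $F$ in $X$. The limit argument of Lemma \ref{formal} gives lifts $\tilde x_i$ on $\hat X_F$.

Near $F$, a multiple of $D$ is an effective Cartier divisor with support $E$. By Lemma \ref{formal} it is defined on $\hat X_F$ by a single function $t$. The $\nu$ functions $t,\tilde x_1,\dots,\tilde x_d$ generate an ideal of definition. As $X$ is Cohen--Macaulay, they make $\hat X_F$ flat over $\Lambda=\Cc[[t,x_1,\dots,x_d]]$.

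By Grothendieck's existence theorem, the graph of this map is the completion of a $\Lambda$-flat closed subscheme $\mathcal F\subset X\times\operatorname{Spec}\Lambda$. The map $\mathcal F\to X$ is dominant, since it induces isomorphisms of complete local rings along $F$. The fibres of $\mathcal F$ have pure dimension $n-\nu$. By flatness and nefness, $L$ is numerically trivial on them. So $L$ has nef dimension at most $\nu$, and it is abundant by Lemma \ref{basic}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The conditions are clearly necessary. For the converse we may assume that $L$ is curve-trivial, and we use induction on $\dim X$. The hypotheses are preserved by pullback. By Theorem \ref{descent} we may assume that $X$ is a smooth variety, and we may replace it by any higher model. By induction, $L$ is semi-ample on every proper closed subscheme.

We claim that $L$ is abundant over $U$. If the image of $X$ in $U$ has positive dimension, this holds because $L$ is semi-ample on the fibres. Otherwise $X$ is projective and $L\sim_\Qq D\geq0$, where we may assume that $D$ has simple normal crossings. The claim is clear if $\nu=\nu(L)$ is $0$ or $\dim X$. In the remaining case $L^\nu\cdot D\equiv0$ and $L^{\nu-1}\cdot D\not\equiv0$. So Proposition \ref{move} applies to the union of the components $S$ of $D$ with $\nu(S)=\nu-1$.

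By \cite[Proposition 6-1-3]{KMM87} and Lemma \ref{basic}, after passing to a higher model there is a contraction $h:X\to T$ with $L=h^*H$, where $H$ is big and curve-trivial. Replacing $H$ by a power, write $H\sim A+G$ with $A$ ample and $G$ effective and Cartier.

Since $L$ is semi-ample on $h^{-1}(G)$, Theorem \ref{descent} shows that $H|_{kG}$ is semi-ample for every $k$. By Fujita vanishing \cite{Kel03}, there is a $k$ such that $H^1(T,mH-kG)=0$ for all $m\geq k$. Hence the stable base locus of $H$ misses $G$. It is also contained in $G$, so it is empty.
\end{proof}

\section{Curve-trivial line bundles and the canonical class}

In this section all varieties are projective. The goal is the following statement.

\begin{thm}\label{positive}
Let $X$ be a normal variety of dimension $n$ and $A$ an ample divisor. Let $L$ be curve-trivial of maximal nef dimension, with $\nu=\nu(L)<n$. Then $K_X\cdot L^\nu\cdot A^{n-\nu-1}>0$.
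\end{thm}

\begin{lem}\label{model}
Let $Y$ be smooth of dimension $n$, and $B$ a reduced simple normal crossing divisor, possibly zero. Let $L$ be nef and Cartier of maximal nef dimension, with $\nu=\nu(L)<n$. Suppose there are a surjection $Y'\to Y$ from a smooth variety of dimension $n'$, and a nef and big divisor $A'$ on $Y'$, such that
$$(K_Y+B)\cdot L^\nu\cdot A'^{\,n'-\nu-1}\le0.$$
Fix an integer $t>2n$. Then finitely many $L$-trivial steps of a $(K_Y+B)$-MMP lead to a $\Qq$-factorial dlt pair $(X,B_X)$ on which $N=K_X+B_X+tL$ lies in the closed movable cone and $N\preceq cL$ for some $c$.
\end{lem}

\begin{proof}
Run a $(K_Y+B+tL)$-MMP with scaling of an ample divisor $A$. By the bound $2n$ on lengths of extremal rays, each step is $L$-trivial, and $L$ stays nef and Cartier. There is no Mori fibre space, because $L$ has maximal nef dimension. By \cite{BCHM10} the scaling numbers $\lambda_i$ tend to zero or reach it.

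Let $X$ be a model after which only flips occur. On the $i$-th model, the transform $Q_i$ of $K_Y+B+tL+\lambda_iA$ is nef. Its transform on $X$ tends to $N$, so $N$ is in the closed movable cone.

We may assume that $Y'$ maps to $X$. Put $P=kL+A'$. On a common model we have $Q_i\preceq K_Y+B+tL+\lambda_iA$. Siu's inequality \cite[Theorem 2.2.15]{Laz04} therefore gives
$$Q_i\preceq n'\,\frac{(K_Y+B+tL+\lambda_iA)\cdot P^{n'-1}}{P^{n'}}\,P.$$
Push this to $Y'$, cut with $n'-n$ fixed ample classes, push to $X$, and let $i\to\infty$. By hypothesis the limiting numerator is at most a constant times $k^{\nu-1}$, while $P^{n'}$ grows like $k^\nu$. We obtain $N\preceq c(L+A''/k)$ for a fixed number $c$ and a fixed class $A''$. Now let $k\to\infty$.
\end{proof}

\begin{prop}\label{abundant}
Assume Theorem \ref{positive} in dimensions at most $n$. Let $(X,\Delta,\Mm)$ be a $\Qq$-g-pair of dimension $n$ with $N=K_X+\Delta+\Mm_X$ pseudo-effective. Let $L$ be curve-trivial with $\nu=\nu(L)<n$, and semi-ample on $\Nlc(X,\Delta,\Mm)$. If $N\cdot L^\nu\cdot A^{n-\nu-1}=0$ for an ample $A$, then $L$ is abundant.
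\end{prop}

\begin{proof}
Take $h:Y\to T$ and $H$ as in Lemma \ref{basic}(3), with $Y$ a log resolution carrying $\Mm$. If a component of $\Delta_Y^{>1}$ dominates $T$, then $H$ is semi-ample and we are done.

Otherwise, the part $B$ of $\Delta_Y^{>0}$ that dominates $T$ is a boundary. The divisor $K_Y+B+\Mm_Y$ is pseudo-effective on a very general fibre of $h$. Also $K_Y+B+\Mm_Y\preceq N+G$ for a divisor $G$ exceptional over $X$.

After adding a small ample divisor, $B+\Mm_Y$ is $\Qq$-linearly equivalent to a klt boundary $B'$ with $K_Y+B'$ big over $T$. For such a boundary, $K_{Y/T}+B'$ is pseudo-effective \cite{BP08}. In the limit $h^*K_T\preceq N+G$, and hence
$$h^*K_T\cdot L^\nu\cdot A^{n-\nu-1}\le0.$$
If $H$ were not big, Lemma \ref{model} would give a birational model of $T$ on which $K\preceq cH$. By Lemma \ref{basic}, $H$ is curve-trivial on that model. This contradicts Theorem \ref{positive}.
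\end{proof}

Let $L$ be nef and Cartier, of maximal nef dimension, on a variety $X$. The \emph{slope} of a positive-dimensional subvariety $V$ is $\nu(V)/\dim V$. It is constant in flat families. There is a countable union $\mathcal B$ of proper closed subsets such that every subvariety not contained in $\mathcal B$ belongs to an irreducible flat covering family. Let $\sigma(X,L)>0$ be the least slope of such a subvariety.

\begin{lem}\label{slope}
Put $\sigma=\sigma(X,L)$ and $n=\dim X$, and let $A$ be ample and Cartier.
\begin{enumerate}
\item For integers $k\geq1$, the Seshadri constant of $P=kL+A$ at a very general point is at least $k^\sigma/n$.
\item Suppose that $X$ is klt, $K_X\preceq cL$ and $\sigma<1$. Let $V$ be a very general member of a covering family of subvarieties of slope $\sigma$ and dimension $d<n$. Then $K_{V^\nr}\cdot L^{\nu(V)}\cdot A^{d-\nu(V)-1}\le0$.
\end{enumerate}
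\end{lem}

\begin{proof}
(1) By integrality, $P^r\cdot V\geq k^{\sigma r}$ for each $r$-dimensional $V\not\subset\mathcal B$. By \cite[Theorem 3.1]{EKL95}, bounds $P^r\cdot V\geq(r\alpha)^r$ for all such $V$ imply that the very general Seshadri constant is at least $\alpha$.

(2) Put $e=n-d$. For a small $\delta>0$ and $m\gg0$, put
$$J=\lfloor mk^\sigma/2n\rfloor,\qquad j=\lceil\delta J\rceil.$$
Let $\Lambda\subset H^0(X,mP)$ consist of the sections with order at least $j$ at the generic point of $V$. The constants $C_1,C_2>0$ below do not depend on $k,m,\delta$.

Cut the family down until it is generically finite over $X$, and resolve it. The fibre $\tilde V$ over $V$ has trivial normal bundle of rank $e$. Filter sections by their order along $\tilde V$. Since $P^d\cdot V=O(k^{\sigma d})$, we get
$$\operatorname{codim}\Lambda\le j^eh^0(\tilde V,mP)\le C_1\delta^eJ^n.$$

Suppose that all of $\Lambda$ vanishes to order at least $j/e$ along a subvariety $V'\supsetneq V$, of codimension $e'<e$. By (1), $mP$ generates $J$-jets at a very general point $x\in V$. By semicontinuity, this vanishing imposes at least as many conditions on $J$-jets at $x$ as at a general point of $V'$. Counting monomials gives $\operatorname{codim}\Lambda\geq C_2\delta^{e'}J^n$. Fix $\delta$ so small that this is impossible.

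In the regular local ring $\Oo_{X,V}$, let $\mathfrak b$ be the base ideal of $\Lambda$. Then $\mathfrak b^{e/j}$ has order at least $e$ at the closed point, and order less than $1$ at all other points. So $\mathfrak b$ has log canonical threshold $\tau\le e/j$, attained at the closed point. Averaging general members of $\Lambda$ gives $\Theta\sim_\Qq\tau mP$ such that $(X,\Theta)$ is lc at the generic point of $V$ and has $V$ as an lc center. Note that $\tau m=O(k^{-\sigma})$.

By subadjunction \cite[Theorem 1.2]{FH23}, $(K_X+\Theta)|_{V^\nr}-K_{V^\nr}$ is the sum of an effective divisor and the pushforward of a nef divisor. Intersect with $\gamma=L^{\nu(V)}A^{d-\nu(V)-1}$. On $V$ we have $L\cdot\gamma=0$, and $K_X\cdot\gamma\le0$ since $V$ is very general. Hence $K_{V^\nr}\cdot\gamma\le\tau m\,A\cdot\gamma$. Let $k\to\infty$.
\end{proof}

Subscripts $1,2$ will denote pullback from the two factors of a square.

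\begin{thm}[{\cite[Theorem 4.3]{HJL26}}]\label{HJL}
Let $Y$ be smooth of dimension $n\geq2$, let $P$ and $L$ be Cartier divisors, and let $k,l,m$ be positive integers. Let $\xi$ be the tautological class of the bundle of quotients $\Pp(\Oo(L_1)\oplus\Oo(L_2))$ over $Y\times Y$. Suppose that $m(P_1+P_2+k\xi)$ generates $l$-jets at a general point, and put $s=l/((n+2)m)$. Then for each $y\in Y$ there is an effective $D\sim_\Qq2P+kL+sK_Y$ with $\operatorname{mult}_yD\geq s$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{positive}]
Take a counterexample of least dimension $n$. Then $1\le\nu<n$. Put $\sigma=\nu/n$. Steps 1--4 apply to every counterexample of dimension $n$.

\emph{Step 1: a good model.} By Lemma \ref{model} with $B=0$, we may assume that $X$ is $\Qq$-factorial and terminal, and that for some $t>2n$ and $c>0$,
\begin{equation}\label{sandwich}
-tL\preceq K_X\preceq cL.
\end{equation}
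In particular $K_X\cdot L^\nu\cdot A^{n-\nu-1}=0$, where $A$ is now an ample Cartier divisor on this model.

Every proper positive-dimensional subvariety not contained in $\mathcal B$ has slope greater than $\sigma$. Otherwise the least slope would be attained by a covering family of proper subvarieties, and Lemma \ref{slope}(2) would give a smaller counterexample.

Call a prime divisor $S$ \emph{vertical} if $\nu(S)<\nu$, and \emph{horizontal} otherwise. Since $(\nu-1)/(n-1)<\sigma$, vertical prime divisors lie in $\mathcal B$. So there are only countably many. A rational function with only vertical poles is constant, since otherwise all its level sets would be vertical.

\emph{Step 2: $L$ is not $\Qq$-linearly equivalent to a divisor $D$ with vertical components.} Suppose that it is. On a log resolution, let $B$ be the support of the pullback of $D$. Its components are vertical, so Lemma \ref{model} applies. In this step we work on the resulting dlt model $(X',B)$, with $N=K_{X'}+B+tL$ and an ample divisor $A'$.

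Consider the form $q(x,y)=x\cdot y\cdot L^{\nu-1}\cdot A'^{\,n-\nu-1}$. By the Hodge index theorem it has at most one positive eigenvalue. As $q(L,L)=0<q(L,A')$, it is negative semi-definite on $L^\perp$. This subspace contains $N$ and all vertical divisors.

Since $N$ is a limit of movable classes, $q(N,N)\geq0$. Hence $q(N,S)=0$ for each component $S$ of $B$. For the same reason $N|_S$ is pseudo-effective. By adjunction and Proposition \ref{abundant} in dimension $n-1$, the bundle $L|_S$ is abundant whenever $\nu(S)=\nu-1$.

Write $D=D^+-D^-$, with effective parts having no common component. From $q(D^+,D)=0$ we get
$$0\le q(D^+,D^-)=q(D^+,D^+)\le0.$$
Thus $\nu(D^+\cap D^-)<\nu-1$. Let $E$ be the union of the components $S$ of $D^+$ with $\nu(S)=\nu-1$. It is non-empty because $q(D,A')>0$, and seminormal because $(X',B)$ is dlt. By Proposition \ref{move}, $L$ is abundant. This is impossible, since $L$ has maximal nef dimension and is not big.

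\emph{Step 3: the Albanese map $\alpha:X\to\mathsf A$ is constant.} Suppose that it is not. By \eqref{sandwich} and minimality of $n$, the bundle $L$ is big over $\mathsf A$. By \cite{BCHM10}, $K_X+(t+1)L$ has a good minimal model over $\mathsf A$, reached by $L$-trivial steps. The further contraction to the ample model $X'$ of $K+(t+2)L$ over $\mathsf A$ is birational and also $L$-trivial.

Thus $X'$ is klt, satisfies \eqref{sandwich}, and has countably many vertical prime divisors. A Cartier multiple $N$ of $K_{X'}+(t+2)L$ is ample over $\mathsf A$. It is nef by the cone theorem, because $\mathsf A$ contains no rational curve.

For $j\geq1$ and $i\in\{0,1\}$ put $\mathcal E_{j,i}=\alpha_*\Oo_{X'}(jN+iL)$. The divisor $jN+iL-K_{X'}$ is nef, and big over $\mathsf A$. So by Kawamata--Viehweg vanishing, the pullback of $\mathcal E_{j,i}$ by any isogeny, twisted by any ample line bundle, has no higher cohomology. By \cite{Hac04}, the Fourier--Mukai transform of the derived dual of $\mathcal E_{j,i}$ is then a sheaf, up to shift. Up to sign, its support is
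$$\{\eta\in\Pic^0\mathsf A: H^0(\mathcal E_{j,i}\otimes\eta)\neq0\}.$$
Every effective divisor numerically equivalent to $jN+iL$ is vertical. So this closed set is countable, hence finite. By \cite{Muk81}, $\mathcal E_{j,i}$ is a homogeneous vector bundle.

By \cite{Bri20}, there is a commutative extension of $\mathsf A$ by an affine group scheme $\Pi$ with the following property: forming associated bundles is a tensor equivalence between finite-dimensional representations of $\Pi$ and homogeneous vector bundles. Apply it to the algebra $\Oo\oplus\bigoplus_j\mathcal E_{j,0}$ and the module $\bigoplus_j\mathcal E_{j,1}$. We find that $(X',L)$ is the bundle associated to an action of an algebraic quotient $G$ of $\Pi$ on a fibre $(F,L|_F)$.

Let $z\in F$ be fixed by $G^\circ$. Its $G$-orbit is finite and defines a subscheme $O_z\subset X'$, finite and \'etale over $\mathsf A$. The components of $O_z$ are abelian varieties on which $L$ is translation invariant. So $O_z$ is a null set.

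Sections of $L$ on the infinitesimal neighbourhoods of $O_z$ are $G$-invariant sections on those of the orbit. Hence, by Lemma \ref{formal}, the connection on $L|_F$ given by the action of $\operatorname{Lie}G$ is formally trivial at $z$. The support of its section $\theta$ is thus closed, invariant and without $G^\circ$-fixed points. By Borel's fixed point theorem it is empty.

Lemma \ref{bott}(2), applied to the components of $F$, shows that $G^\circ$ acts trivially on $F$. So the null sets $O_z$ cover $X'$, a contradiction.

\emph{Step 4: birational self-maps.} Let $\mathcal G$ be the set of birational self-maps $g$ of $X$ with $\nu(L+g^*L)=\nu$ on the graph. The use of Siu's inequality in Lemma \ref{model} shows that this means $g^*L\preceq c'L$ and $L\preceq c'g^*L$ for some $c'$. So $\mathcal G$ is a group. We claim that the graphs of its elements lie in a countable union of proper subvarieties of $X\times X$.

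First, $g\in\mathcal G$ contracts no horizontal divisor. Let $p,p':Y\to X$ resolve its graph, and put $\gamma=p^*(L^\nu A^{n-\nu-1})$. Then $K_Y\cdot\gamma=0$, and $p'^*K_X\cdot\gamma=0$ by \eqref{sandwich}. As $X$ is terminal, every $p'$-exceptional divisor has degree zero against $\gamma$, as required.

Suppose that the claim fails. The Hilbert scheme has countably many components, so there is an irreducible algebraic family $(g_s)$ in $\mathcal G$ whose graphs are dense in $X\times X$. Let $\mathfrak g$ be the space of rational vector fields on $X$ without horizontal poles. For any algebraic family in $\mathcal G$, the fields $g_s^*(\partial g_s/\partial s)$ at a general $s$ lie in $\mathfrak g$, by the previous paragraph. So $\mathfrak g$ contains generically independent fields $v_1,\dots,v_n$.

The divisor of $v_1\wedge\dots\wedge v_n$ is anticanonical, so it has degree zero against $L^\nu A^{n-\nu-1}$. It has no horizontal pole, hence no horizontal zero. Thus the $v_i$ form a frame at the generic point of every horizontal divisor. The coefficients of any $v\in\mathfrak g$ in this frame are constant by Step 1. So $\dim\mathfrak g=n$, and every algebraic family of distinct elements of $\mathcal G$ has dimension at most $n$.

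The family $(g_s^{-1}g_{s'})$ and its successive powers therefore form an increasing sequence of irreducible families, all of dimension $n$. So the first is generically closed under products and inverses. By Weil's theorem \cite{Wei55}, it comes from a connected algebraic group $G$ with Lie algebra $\mathfrak g$. This group acts on a birational model of $X$ with a dense orbit $G/\Gamma$, where $\Gamma$ is finite.

By Step 3 and Chevalley's theorem, $G$ is affine, and so is $G/\Gamma$. A non-constant regular function $f$ on $G/\Gamma$ lies in a finite-dimensional $\mathfrak g$-module. By Step 1 it has a pole along a horizontal divisor. Some $v_i$ is transverse to this divisor, and then the functions $v_i^kf$ have unbounded pole order. This contradiction proves the claim.

\emph{Step 5: the bundle over $X\times X$.} Let $Z=\Pp(\Oo(L_1)\oplus\Oo(L_2))$ and $\mathcal L=L_1+L_2+\xi$. The divisor $\xi$ is nef, and $\mathcal L$ has maximal nef dimension. Put $P=kL+A$.

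Apply Theorem \ref{HJL} on a resolution of $X$, at a very general point. Intersecting the resulting divisor with $P^{n-1}$ and using Lemma \ref{slope}(1), we get
$$s\,(k^\sigma/n)^{n-1}\le3P^n+s\,K_X\cdot P^{n-1}.$$
Here $P^n=O(k^\nu)$ and $K_X\cdot P^{n-1}=O(k^{\nu-1})$, while $\sigma(n-1)=\nu-\sigma>\nu-1$. So $s=O(k^\sigma)$.

Hence the very general Seshadri constant of $k\mathcal L+A_1+A_2$ is $O(k^\sigma)$. Since $\mathcal L+A_1+A_2$ is ample, Lemma \ref{slope}(1) gives $\sigma(Z,\mathcal L)\le\sigma$. Let $W\subset Z$ be a very general member of a covering family of slope at most $\sigma$, and let $V$ be its image in $X\times X$.

In a fibration, the sum of a nef class from the base and a nef class on the total space has numerical dimension at least that of the first on the base plus that of the second on a general fibre. Apply this to $W\to V\to p_i(V)$ for $i=1,2$. A fibre of $Z\to X\times X$ has slope $1$. So Step 1 shows that $W\to V$ is generically finite, that $W$ has slope exactly $\sigma$, and that one of the following holds.
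\begin{enumerate}
\item[(i)] The general fibre of one projection of $V$, say $p_1$, is all of $X$.
\item[(ii)] $V$ has dimension $n$, dominates both factors, and $\nu((L_1+L_2)|_V)=\nu$.
\end{enumerate}

In case (i), a component $W'$ of a general fibre of $W\to p_1(V)$ is generically finite over the second factor, and $\nu(\mathcal L|_{W'})\le\nu$. The two distinguished sections of $Z$ cut out effective divisors on $W'$, of classes $\xi$ and $\xi-L_2$. Both have degree zero against $L_2^\nu A_2^{n-\nu-1}$. Their pushforwards to $X$ are therefore vertical, and their difference is a positive multiple of $L$. This contradicts Step 2.

In case (ii), the same inequality for fibrations gives $\sigma(X\times X,L_1+L_2)=\sigma$. Let $\tilde V$ be a resolution of $V$, and put $\gamma=(L_1+L_2)^\nu(A_1+A_2)^{n-\nu-1}$. Lemma \ref{slope}(2) gives $K_{\tilde V}\cdot\gamma\le0$, and \eqref{sandwich} gives $p_i^*K_X\cdot\gamma=0$. So the effective divisors $K_{\tilde V}-p_i^*K_X$ have degree zero against $\gamma$. It follows that all branch divisors of both projections are vertical.

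There are only countably many normal finite covers of $X$ whose branch divisors are vertical, by purity and finite generation of fundamental groups. So we can fix two such covers $X',X''$ such that those $V$ which come from birational maps $X'\dashrightarrow X''$ lie in no countable union of proper subvarieties.

By the ramification formula, $(X',L)$ is again a counterexample of dimension $n$. Composing these birational maps with the inverse of one of them contradicts Step 4 for $X'$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $mL$ and $(m+1)L$ are generated, then both are trivial on every null curve, and so is $L$. Thus (a) and (b) are necessary.

Conversely, assume (a) and (b). By Theorem \ref{criterion}, $L$ is semi-ample on $\Nlc(X,\Delta,\Mm)$. By Lemma \ref{basic}(2) it suffices to show that $L$ is semi-ample. Increase $a$ to a rational number and add $\overline A$ to $\Mm$. Then $K_X+\Delta+\Mm_X\sim_\Qq aL$. We use induction on $\dim X$.

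\emph{Step 1: $L$ is semi-ample on $\Ngklt(X,\Delta,\Mm)$.} Take a gdlt modification $Y\to X$ \cite[Theorem 2.9]{FS23}. This means that
$$aL\sim_\Qq K_Y+B+G+\Mm_Y,$$
where $(Y,B,\Mm)$ is $\Qq$-factorial gdlt and $G\geq0$ is supported on $\lfloor B\rfloor$. The images of $G$ and $\lfloor B\rfloor$ are $\Nlc$ and $\Ngklt$.

The bundle $L$ is semi-ample on $\Supp G$. On a component $S$ of $\lfloor B\rfloor$ not contained in $G$, adjunction gives a g-pair whose non-glc locus lies in $G\cap S$. By induction $L|_S$ is semi-ample. Now Theorem \ref{descent} proves the claim.

\emph{Step 2: $L$ is semi-ample on $X$.} By Theorem \ref{positive} and Proposition \ref{abundant}, $L$ is abundant on a very general fibre of $X$ over its image in $U$. As $U$ is affine, $L\sim_\Qq D$ for some $D\geq0$.

Write $\Nlc_c$ and $\Ngklt_c$ for the loci of $(X,\Delta+cD,\Mm)$. On a fixed log resolution, let $c_1<\dots<c_r$ be the positive values of $c$ at which some component of the pullback of $D$ gets coefficient exactly $1$. Put $c_0=0$. Then
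$$\Nlc_{c_{i+1}}\subset\Ngklt_{c_i}\qquad\text{and}\qquad\Supp D\subset\Ngklt_{c_r}.$$
Applying Step 1 to these g-pairs in turn shows that $L$ is semi-ample on $\Supp D$. On a subvariety not contained in $D$, a multiple of $L$ has a nonzero section. So $L$ is semi-ample by Theorem \ref{criterion}.

\emph{Step 3: the last assertion.} Return to the original g-pair, and assume that it is glc and that $L|_\Sigma$ is curve-trivial. We may take $a$ rational, since increasing $a$ only shrinks $\Sigma$. We use the following facts, in which $X$ counts as a center.
\begin{itemize}
\item Unions of centers are Du Bois, hence seminormal \cite[Theorem 1.6]{LX22}.
\item Intersections of centers are unions of centers, and each center is unibranch away from smaller centers \cite[Lemma 2.6]{Xie22}.
\item Subadjunction gives a glc $\Qq$-g-pair on the normalization $V^\nr$ of a center $V$. Its non-gklt locus $\partial V^\nr$ is the preimage of the smaller centers (\cite{HL21}; see the proof of \cite[Theorem 3.2]{Xie22}).
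\item Suppose that $A|_{V^\nr}$ is big. Then for $m\gg0$ every section of $mL$ on the reduced scheme $\partial V^\nr$ extends to $V^\nr$. If $mL$ is generated on $\partial V^\nr$ for all $m\gg0$, then the same holds on $V^\nr$ (\cite[Lemma 2.4]{Xie22} and \cite[Theorems 8.1 and 13.1]{Fuj11}).
\end{itemize}
By the part already proved, $L$ is semi-ample on $V^\nr$ for every center $V\subset\Sigma$. By Theorem \ref{descent} and Lemma \ref{basic}(2), $mL|_\Sigma$ is generated for all $m\gg0$.

Following Ambro and Fujino, we now add the other centers one at a time. Let $W\supset\Sigma$ be a union of centers, possibly empty, on which $mL$ is generated for all $m\gg0$. Let $V$ be minimal among the centers not contained in $W$. Then $A|_{V^\nr}$ is big, and $\partial V^\nr$ is the preimage of $W$. So $L|_{V^\nr}=g^*H$ for a contraction $g$ and an ample line bundle $H$.

The map $V^\nr\to V$ is bijective away from $W$. By seminormality, sections on $W$ and on $V^\nr$ that agree on $\partial V^\nr$ define a section on $W\cup V$. Hence for $m\gg0$ all sections of $mL|_W$ extend to $W\cup V$. These extensions generate along $W$ and over $g(\partial V^\nr)$.

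The sections of $H^m$ vanishing on $g(\partial V^\nr)$ extend by zero to $W\cup V$, and they generate at the remaining points. So $mL$ is generated on $W\cup V$ for all $m\gg0$. After finitely many steps we reach $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), $L$ is big on every subvariety not contained in $\mathbb E(L)$, so Theorem \ref{criterion} applies. Part (2) follows from Theorems \ref{main} and \ref{descent}. In (3), $L$ is semi-ample by Theorem \ref{main}, and the morphism it defines contracts no curve.
\end{proof}

\end{document}
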